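\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{obs}[thr]{Observation}

\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{quest}[thr]{Question}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\pc{\operatorname{pc}}
\def\xc{\operatorname{xc}}
\def\conv{\operatorname{conv}}

\begin{document}

\title{Square-root extensions of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof that the extension complexity of a convex $n$-gon is at most $115\sqrt{n}$. This implies Shitov's bound $147\,n^{2/3}$ and is optimal up to the constant factor.
\end{abstract}

\maketitle

Shitov~\cite{Shi} proved that $147\,n^{2/3}$ linear inequalities suffice to describe any convex $n$-gon if auxiliary variables are allowed. We prove his theorem by a much shorter argument, which also gives a complete answer to the following question.

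\begin{quest}\label{quest}
Let $\pc(n)$ be the largest extension complexity of a convex $n$-gon. What is the order of growth of $\pc(n)$?
\end{quest}

\section{Introduction}

The \textit{extension complexity} $\xc(P)$ of a polytope $P$ is the least number of facets of a polytope that can be projected linearly onto $P$. It measures the size of the smallest linear program that models $P$, and it can be far below the number of facets of $P$. For instance, it is $O(\log n)$ for the regular $n$-gon~\cite{BN, FRT}.

Yannakakis~\cite{Yan} translated this notion into linear algebra. Evaluating the facet inequalities of $P$ at its vertices gives the \textit{slack matrix}, and $\xc(P)$ is the \textit{nonnegative rank} of this matrix, that is, the least number of nonnegative rank-one matrices that add up to it. We work on the algebraic side of this correspondence. Only its easy direction is needed, and we reprove that direction in Lemma~\ref{lemyan}.

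\section{Bounds for polygons}\label{secold}

Fiorini, Rothvo\ss{} and Tiwary~\cite{FRT} showed that $\pc(n)\geqslant\sqrt{2n}$, and Padrol~\cite{Pad} improved the constant in this bound. The trivial estimate $\pc(n)\leqslant n$ was lowered to $\lceil 6n/7\rceil$ in~\cite{PP, Shi7}. Shitov~\cite{Shi} then obtained $o(n)$ and later $147\,n^{2/3}$, and he conjectured that $\pc(n)/\sqrt{n}$ is unbounded. Kwan, Sauermann and Zhao~\cite{KSZ} proved the bound $24\sqrt{n}$ for polygons inscribed in a circle and suggested that $O(\sqrt n)$ holds in general. Recently, Black, Hertrich, Kober and Loho~\cite{BHKL} established $O(\sqrt n)$ for a relaxed parameter, the virtual extension complexity. They list Question~\ref{quest} as open, with $O(n^{2/3})$ as the best upper bound.

\begin{thr}\label{thrmain}
For every $n\geqslant3$, one has $\pc(n)\leqslant115\sqrt{n}$. In particular, $\pc(n)\leqslant 147\,n^{2/3}$.
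\end{thr}

Two parts of our proof come from earlier work. The plan of repeatedly removing a large set of vertices of small complexity is taken from~\cite{Shi}. The factorization in Lemma~\ref{lemfactor} is a matrix form of the gluing construction in~\cite[Section~6]{Shi}, and it follows the scheme of~\cite{KSZ}, where the vertices are rescaled so that the diagonal blocks of the slack matrix can be subtracted with few vectors. In~\cite{KSZ}, the rescaling for inscribed polygons rests on an inequality between products of slacks that uses the circle.

Our contribution is a simple way to find such a rescaling for an arbitrary polygon (Sections~\ref{secsides} and~\ref{secextr}). It replaces the acute polyhedra, their diagrams and the trigonometric analysis of slanted sequences in~\cite{Shi}. We use two classical devices along the way: Monge's exchange of crossing segments in an optimal matching, and the construction of potentials from shortest paths.

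\section{Preliminaries}

For a finite set $V\subset\R^2$, let $r(V)$ be the least number of nonnegative functions $\varphi_i\colon V\to\R$ such that every affine function which is nonnegative on $V$ agrees on $V$ with a nonnegative combination of the $\varphi_i$. Affine bijections of the plane do not change $r(V)$. Taking indicators of points, and extending functions by zero, we see that
\begin{equation}\label{eqeasy}
r(V)\leqslant|V|\qquad\mbox{and}\qquad r(V\cup V')\leqslant r(V)+r(V')\quad\mbox{for disjoint } V, V'.
\end{equation}
Suppose $V$ is the vertex set of a polygon $P$, and let $f_e\geqslant0$ be the inequality defining an edge $e$. By Farkas' lemma, every affine function that is nonnegative on $P$ is a nonnegative combination of the $f_e$. So in this case it is enough to represent the functions $f_e$.

\begin{lem}[Yannakakis~\cite{Yan}]\label{lemyan}
If $V$ is the vertex set of a convex polygon $P$, then $\xc(P)\leqslant r(V)$.
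\end{lem}

\begin{proof}
Write $f_e=\sum_i c_{ei}\varphi_i$ on $V$ with $c_{ei}\geqslant0$, and discard every $\varphi_i$ whose coefficients are all zero. Let $Q$ consist of the pairs $(p,z)$ with $p\in\R^2$, $z\geqslant0$ and $f_e(p)=\sum_ic_{ei}z_i$ for all $e$. The projection of $Q$ to the plane lies in $P$. It contains every $v\in V$, as we can take $z_i=\varphi_i(v)$, so it equals $P$. Finally, $Q$ is bounded and is defined by equations and at most $r(V)$ inequalities.
\end{proof}

The proof of Theorem~\ref{thrmain} goes as follows. We cut a convex chain into blocks of consecutive vertices (Section~\ref{seccups}). If a family of blocks is \textit{balanced}, then its union has small complexity (Section~\ref{secbal}). Balancedness can be checked separately at the left and right ends of the blocks (Section~\ref{secsides}). Among any nine blocks, there is one that passes a local test at both ends, and the blocks that pass in the same way form a balanced family (Section~\ref{secextr}). Hence a ninth of the vertices can be removed at the cost $O(\sqrt n)$, and an induction finishes the proof (Section~\ref{seccompl}).

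\section{Cups and blocks}\label{seccups}

We write $x(p)$ for the abscissa of a point $p$. Take a finite set of points with distinct abscissas, and join consecutive points, from left to right, by segments called \textit{links}. The set is a \textit{cup} if the slopes of the links strictly increase. Every subset of a cup is a cup. Until Section~\ref{seccompl}, we work in one fixed cup.

For a link $e$ on the line $y=\sigma_ex+c$, we put $g_e(x,y)=y-\sigma_ex-c$. Let $\sigma(u)$ be the slope of the link over the abscissa $u$. For every point $v$ of the cup,
\begin{equation}\label{eqint}
g_e(v)=\int_I|\sigma(u)-\sigma_e|\,du,
\end{equation}
where $I$ is the interval between $x(v)$ and the abscissa of any point of $e$. In particular, $g_e(v)>0$ unless $v$ is an endpoint of $e$.

\begin{defn}
A \textit{block} $B$ is a set of at least three consecutive points of the cup. Its \textit{width} $\lambda(B)>0$ is the difference between the abscissas of its last and first points. Its \textit{bend} $\mu(B)>0$ is the difference between the slopes of its last and first links. We write $g_B^-$ and $g_B^+$ for the functions $g_e$ of its first and last links, respectively. The notation $B<B'$ means that all of $B$ lies strictly to the left of all of $B'$.
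\end{defn}

\begin{obs}\label{obsslack}
Let $B$, $B'$ be blocks, and let $v\in B$, $v'\in B'$.

\noindent (a) We have $g_B^+(v)\leqslant\lambda(B)\mu(B)$.

\noindent (b) If $B<T<T'<B'$ for some blocks $T$, $T'$, then $g_B^+(v')\geqslant\mu(T)\lambda(T')$.

\noindent (c) If $B'<B$, then $g_B^+(v')$ is at least each of the three numbers
$$g_B^+(v),\qquad g_{B'}^+(v'),\qquad \mu(B)\,g_{B'}^+(v')/\mu(B').$$
\end{obs}

\begin{proof}
Let $b$, $b'$ be the abscissas of the last points of $B$, $B'$. We use~\eqref{eqint} with $e$ the last link of $B$. Over $B$, the integrand is at most $\mu(B)$, so
\begin{equation}\label{eqown}
g_B^+(v)\leqslant(b-x(v))\,\mu(B),
\end{equation}
which gives (a). In (b), the integrand is at least $\mu(T)$ over the whole of $T'$.

The first bound in (c) holds because $[x(v'),b]$ contains $[x(v),b]$. For the other two, integrate over $[x(v'),b']$ only. On this interval, the integrand is at least the one for $g_{B'}^+(v')$, which gives the second bound. It is also at least $\mu(B)$, so $g_B^+(v')\geqslant(b'-x(v'))\mu(B)$. Applying~\eqref{eqown} to $B'$ gives the third bound.
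\end{proof}

\section{Balanced families}\label{secbal}

Given blocks $B_1<\ldots<B_m$, we abbreviate $g_{B_s}^\pm$ to $g_s^\pm$.

\begin{defn}\label{defbal}
The family $B_1<\ldots<B_m$ is \textit{balanced} if, for every choice of points $v_1\in B_1,\ldots,v_m\in B_m$, there are positive numbers $\alpha_1,\ldots,\alpha_m$ such that
\begin{equation}\label{eqbal}
\alpha_j\,g(v_j)\geqslant\alpha_s\,g(v_s)\qquad\mbox{for all $s$, $j$ and all $g\in\{g_s^-,g_s^+\}$.}
\end{equation}
\end{defn}

\begin{lem}\label{lemfactor}
If $U$ is the union of a balanced family of $m$ blocks with $\delta$ points each, then $r(U)\leqslant4m+\delta$.
\end{lem}

\begin{proof}
Let $v_{s1},\ldots,v_{s\delta}$ be the points of $B_s$ from left to right. For each $t$, let $\alpha_{1t},\ldots,\alpha_{mt}$ be the numbers that Definition~\ref{defbal} provides for $v_{1t},\ldots,v_{mt}$. Define $\psi_t\colon U\to\R$ to be $1/\alpha_{jt}$ at $v_{jt}$, for every $j$, and zero elsewhere. For an affine function $f$ and an index $s$, define $R_sf\colon U\to\R$ by
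$$(R_sf)(v_{jt})=f(v_{jt})-\frac{\alpha_{st}}{\alpha_{jt}}\,f(v_{st}).$$
The map $R_s$ is linear, and on $U$ we have
\begin{equation}\label{eqsplit}
f=R_sf+\sum_{t=1}^\delta\alpha_{st}\,f(v_{st})\,\psi_t.
\end{equation}

Let $h_s$ be the signed vertical height above the line through $v_{s1}$ and $v_{s\delta}$. This affine function is nonpositive on $B_s$ and positive on $U\setminus B_s$. Hence $R_sh_s\geqslant0$ on $U\setminus B_s$, while $R_sh_s=0$ on $B_s$. By~\eqref{eqbal}, the functions $R_sg_s^-$ and $R_sg_s^+$ are nonnegative as well.

Now let $e$ be a link inside $B_s$. The zero lines of $g_s^-$, $g_s^+$, $h_s$ bound a triangle, so we can write
$$g_e=c^-g_s^-+c^+g_s^++c\,h_s.$$
Evaluating at $v_{s\delta}$ and at $v_{s1}$ gives $c^-\geqslant0$ and $c^+\geqslant0$. At the midpoint of $e$ we have $g_e=0$, $g_s^\pm\geqslant0$ and $h_s<0$, so $c\geqslant0$ too. By~\eqref{eqsplit}, the function $g_e$ is therefore a nonnegative combination of $R_sg_s^-$, $R_sg_s^+$, $R_sh_s$ and $\psi_1,\ldots,\psi_\delta$ on $U$.

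Thus $3m+\delta$ nonnegative functions represent all edges of $\conv U$ inside the blocks. Only $m$ edges remain: the $m-1$ edges between consecutive blocks, and the edge from $v_{11}$ to $v_{m\delta}$. We add their $m$ defining functions to the list.
\end{proof}

\section{Balancing one side at a time}\label{secsides}

The condition~\eqref{eqbal} asks for one set of weights that serves both $g_s^-$ and $g_s^+$. We now show that the two sides may be treated independently.

\begin{defn}\label{defside}
The family $B_1<\ldots<B_m$ is \textit{right-balanced} if, for every choice of points $v_s\in B_s$, there are nonnegative numbers $\xi_s$, $\eta_s$ such that
\begin{equation}\label{eqside}
g_s^+(v_j)\geqslant\xi_s\eta_j\quad\mbox{for all $s$, $j$, with equality if $s=j$.}
\end{equation}
It is \textit{left-balanced} if the same holds with $g_s^-$ in place of $g_s^+$.
\end{defn}

\begin{lem}\label{lemsides}
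A family that is both right-balanced and left-balanced is balanced.
\end{lem}

\begin{proof}
Fix the points $v_s\in B_s$. Let $J\subseteq\{1,\ldots,m\}$, and for each $s\in J$ let $g_s$ be one of $g_s^-$, $g_s^+$, subject to $g_s(v_s)>0$. We claim that every permutation $\pi$ of $J$ satisfies
\begin{equation}\label{eqperm}
\prod_{s\in J}g_s(v_{\pi(s)})\geqslant\prod_{s\in J}g_s(v_s).
\end{equation}
It suffices to consider a permutation $\pi$ that minimizes the left-hand side. Note that $g_s(v_j)>0$ for all $s,j\in J$. Let $p_s$ be the midpoint of the link on which $g_s$ vanishes, and draw the \textit{chord} from $p_s$ to $v_{\pi(s)}$ for each $s\in J$.

\textit{Step 1: the endpoints of two chords never alternate from left to right.} Suppose they do for the chords $p_sv$ and $p_jw$, where $v=v_{\pi(s)}$ and $w=v_{\pi(j)}$. The four endpoints lie on a convex polygonal line. The link through $p_s$ contains none of the other three, and the same is true for $p_j$, so no three of them are collinear. The chords are then the diagonals of a convex quadrilateral, and they meet at a point
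$$(1-a)\,p_s+a\,v=(1-b)\,p_j+b\,w\qquad\mbox{with } 0<a,b<1.$$
We apply $g_s$ and $g_j$ to this equality. Since $g_s(p_s)=g_j(p_j)=0$, while $g_s(p_j)$ and $g_j(p_s)$ are positive, we get
$$a\,g_s(v)>b\,g_s(w)\qquad\mbox{and}\qquad b\,g_j(w)>a\,g_j(v).$$
Hence $g_s(v)g_j(w)>g_s(w)g_j(v)$. Exchanging $\pi(s)$ and $\pi(j)$ would decrease the product, which is a contradiction.

\textit{Step 2: the chords do not mix the two sides.} Let $J^+$ be the set of $s\in J$ with $g_s=g_s^+$, and let $J^-=J\setminus J^+$. Number the $2|J|$ points $p_s$, $v_s$ from left to right, starting with $1$. The two points with the same index $s$ receive numbers $2i-1$ and $2i$ for some $i$, and $v_s$ comes first exactly when $s\in J^+$. So $p_s$ is even if and only if $s\in J^+$, and $v_j$ is odd if and only if $j\in J^+$. By Step~1, the points lying between the endpoints of a chord are matched to each other, so the endpoints have opposite parities. Therefore $\pi$ preserves $J^+$ and $J^-$. Now~\eqref{eqside} gives
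$$\prod_{s\in J^+}g_s(v_{\pi(s)})\geqslant\prod_{s\in J^+}\xi_s\eta_{\pi(s)}=\prod_{s\in J^+}\xi_s\eta_s=\prod_{s\in J^+}g_s(v_s),$$
and left-balancedness gives the same inequality for $J^-$. This proves~\eqref{eqperm}.

\textit{Step 3: the weights.} Consider a directed multigraph on $\{1,\ldots,m\}$. For all $s\neq j$ and each $g\in\{g_s^-,g_s^+\}$ with $g(v_s)>0$, it has an arc from $s$ to $j$ of weight $g(v_j)/g(v_s)>0$. The weight of a walk is the product of the weights of its arcs, and the empty walk has weight $1$. By~\eqref{eqperm}, every simple cycle has weight at least $1$. Hence the minimum weight $\alpha_s$ of a walk starting at $s$ is attained on a simple path, and it is positive. For each arc we have $\alpha_s\leqslant\alpha_j\,g(v_j)/g(v_s)$, which is~\eqref{eqbal}. The remaining cases of~\eqref{eqbal}, where $s=j$ or $g(v_s)=0$, are trivial.
\end{proof}

\section{Extracting a balanced family}\label{secextr}

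A \textit{window} is a set of nine disjoint blocks. For windows, $W<W'$ means that every block of $W$ precedes every block of $W'$.

\begin{defn}\label{deftype}
A block $B$ of a window $W$ has \textit{right type} $1$, $2$ or $3$ if there are blocks $T,T'\in W$, called its \textit{witnesses}, that satisfy the respective condition:

\smallskip

(1) $B<T<T'$ and $\lambda(B)\mu(B)\leqslant\mu(T)\lambda(T')$;

(2) $T<T'<B$ and $\lambda(B)\mu(B)\leqslant\mu(T)\lambda(T')$;

(3) $T<B<T'$, $\lambda(B)\leqslant\lambda(T)$ and $\mu(B)\leqslant\mu(T')$.

\smallskip

\noindent The \textit{left types} are defined by reversing the order of the blocks in (1)--(3). A block may have several types or none.
\end{defn}

The reflection $x\mapsto-x$ takes cups to cups, preserves widths and bends, reverses the order of blocks, and exchanges $g_B^-$ with $g_B^+$. So every statement about right types has a mirror version for left types.

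\begin{lem}\label{lemtype}
Let $W_1<\ldots<W_m$ be windows. If blocks $B_s\in W_s$ have a common right type, then the family $B_1<\ldots<B_m$ is right-balanced. If they have a common left type, then it is left-balanced.
\end{lem}

\begin{proof}
By reflection, we only need the first statement. Fix points $v_s\in B_s$, and write $\lambda_s=\lambda(B_s)$, $\mu_s=\mu(B_s)$, $q_s=g_s^+(v_s)$. Let $T_s$, $T_s'$ be the witnesses of $B_s$. We set
$$(\xi_s,\eta_s)=(q_s,\,1),\qquad(\xi_s,\eta_s)=(1,\,q_s),\qquad(\xi_s,\eta_s)=(\mu_s,\,q_s/\mu_s)$$
for the types $1$, $2$, $3$, respectively. Then~\eqref{eqside} is an equality for $j=s$. For $j<s$, the three required inequalities are exactly the three bounds in Observation~\ref{obsslack}(c). For $j>s$, we use parts (b) and (a) of that observation, as follows.

In type $1$, we have $B_s<T_s<T_s'<B_j$, so
$$g_s^+(v_j)\geqslant\mu(T_s)\lambda(T_s')\geqslant\lambda_s\mu_s\geqslant q_s=\xi_s\eta_j.$$

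In type $2$, we have $B_s<T_j<T_j'<B_j$, so
$$g_s^+(v_j)\geqslant\mu(T_j)\lambda(T_j')\geqslant\lambda_j\mu_j\geqslant q_j=\xi_s\eta_j.$$

In type $3$, we have $B_s<T_s'<T_j<B_j$, so
\[g_s^+(v_j)\geqslant\mu(T_s')\lambda(T_j)\geqslant\mu_s\lambda_j\geqslant\mu_s\,q_j/\mu_j=\xi_s\eta_j.\qedhere\]
\end{proof}

It remains to see that blocks with types are plentiful. This is a statement about ten positive numbers, and it involves no geometry.

\begin{lem}\label{lemfive}
Among any five blocks of a window, at least one has a right type.
\end{lem}

\begin{proof}
Suppose not, and let $\lambda_i$, $\mu_i$ be the widths and bends of the five blocks, numbered from left to right. For all $1\leqslant i<j<k\leqslant5$, we then have
$$(\mathrm{A}_{ijk})\ \ \lambda_i\mu_i>\mu_j\lambda_k,\qquad
(\mathrm{B}_{ijk})\ \ \lambda_k\mu_k>\mu_i\lambda_j,\qquad
(\mathrm{C}_{ijk})\ \ \lambda_j>\lambda_i\ \mbox{ or }\ \mu_j>\mu_k.$$
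The conditions $(\mathrm{C}_{i3k})$ show that $\lambda_3>\max\{\lambda_1,\lambda_2\}$ or $\mu_3>\max\{\mu_4,\mu_5\}$. The substitution $(\lambda_i,\mu_i)\mapsto(\mu_{6-i},\lambda_{6-i})$ preserves the whole system and exchanges these two options, so we may assume that $\lambda_3>\max\{\lambda_1,\lambda_2\}$.

By $(\mathrm{A}_{123})$, we have $\lambda_1\mu_1>\mu_2\lambda_3>\mu_2\lambda_1$, so $\mu_1>\mu_2$. Next, $(\mathrm{B}_{123})$ and $(\mathrm{A}_{234})$ give
$$\lambda_3\mu_3>\mu_1\lambda_2>\lambda_2\mu_2>\mu_3\lambda_4,$$
so $\lambda_3>\lambda_4$. Then $(\mathrm{C}_{345})$ forces $\mu_4>\mu_5$. Finally, $(\mathrm{A}_{245})$ and $(\mathrm{B}_{235})$ give
$$\lambda_2\mu_2>\mu_4\lambda_5>\lambda_5\mu_5>\mu_2\lambda_3>\lambda_2\mu_2,$$
which is a contradiction.
\end{proof}

\begin{cor}\label{cornine}
Every window contains a block with both a right type and a left type.
\end{cor}

\begin{proof}
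By Lemma~\ref{lemfive} and its mirror version, at most four of the nine blocks lack a right type, and at most four lack a left type.
\end{proof}

\section{Completing the proof}\label{seccompl}

\begin{thr}\label{thrcup}
If $V$ is a cup with $n$ points, then $r(V)\leqslant81\sqrt n$.
\end{thr}

\begin{proof}
We use induction on $n$. For $\sqrt n\leqslant81$, the bound follows from $r(V)\leqslant n$. Assume $\sqrt n>81$, and put $\delta=\lfloor\sqrt n/3\rfloor$. Then $\delta\geqslant 27$ and
\begin{equation}\label{eqdelta}
81\delta>27\sqrt n-81>26\sqrt n.
\end{equation}
Cut the first $9\delta^2\leqslant n$ points of $V$ into $9\delta$ blocks of $\delta$ points, and group these into $\delta$ consecutive windows. By Corollary~\ref{cornine}, we can select in each window one block together with a right type and a left type that it has. Let $U$ be the union of the selected blocks, so that $|U|=\delta^2$.

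Sort the selected blocks into at most nine families according to their pairs of types. Each family is balanced by Lemmas~\ref{lemtype} and~\ref{lemsides}. The families contain $\delta$ blocks in total, so Lemma~\ref{lemfactor} and~\eqref{eqeasy} give
$$r(U)\leqslant4\delta+9\delta=13\delta.$$
The set $V\setminus U$ is a cup with $n-\delta^2$ points. By~\eqref{eqeasy}, the inductive hypothesis and~\eqref{eqdelta},
\[r(V)\leqslant13\delta+81\sqrt{n-\delta^2}\leqslant13\delta+81\sqrt n-\frac{81\delta^2}{2\sqrt n}\leqslant81\sqrt n.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrmain}]
Let $V$ be the vertex set of a convex $n$-gon $P$, and choose coordinates in which the vertices have distinct abscissas. The $n_1$ vertices on the lower boundary of $P$ form a cup. The other $n_2=n-n_1$ vertices form a cup after the reflection $y\mapsto-y$. Lemma~\ref{lemyan}, the inequality~\eqref{eqeasy} and Theorem~\ref{thrcup} now give
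\begin{equation}\label{eqfinal}
\xc(P)\leqslant r(V)\leqslant81\left(\sqrt{n_1}+\sqrt{n_2}\right)\leqslant81\sqrt{2n}<115\sqrt n.
\end{equation}
Since $115\sqrt n\leqslant147\,n^{2/3}$ for all $n\geqslant1$, both assertions follow.
\end{proof}

\section{Concluding remarks}

Together with the lower bound of~\cite{FRT}, Theorem~\ref{thrmain} gives
$$\sqrt{2n}\leqslant\pc(n)\leqslant115\sqrt n,$$
so the answer to Question~\ref{quest} is $\Theta(\sqrt n)$. This disproves the conjecture in the concluding section of~\cite{Shi} and confirms the planar case of the one suggested in~\cite{KSZ}. We have not tried to optimize the constant.

By a standard reduction (see~\cite{Shi7}), a nonnegative matrix of rank three with $n$ columns has nonnegative rank at most $115\sqrt n$. Indeed, delete the zero columns and scale the others to have sum one. Their convex hull is a polygon whose vertex set $V$ has at most $n$ points, and every row is an affine function that is nonnegative on $V$. So the columns in $V$ are nonnegative combinations of $r(V)$ nonnegative vectors. The other columns are convex combinations of those in $V$, and~\eqref{eqfinal} applies.

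The conjecture of~\cite{KSZ} predicts the bound $O(\sqrt n)$ for polytopes with $n$ vertices in every fixed dimension. Our proof relies on the linear order of the vertices along a cup, and it does not address dimensions three and higher.

\end{document}
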